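\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}

\title{On Nilpotence in the $E_2$ Page of the May Spectral Sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short elementary proof of Lin's theorem that, in the $E_2$ page of the May spectral sequence at the prime $2$, $h_nx\neq 0$ implies $h_n^ix\neq 0$ for all $i$.
We use one long exact sequence, conjugation by $2\times 2$ matrices and a change of variables.
The argument shows that the whole $E_2$ page is nilpotent free, as Lin conjectured.
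As an application we prove that the $E_2$ page is generated by the classes that May predicted.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
The cohomology of the Steenrod algebra is the input of the Adams spectral sequence for the stable homotopy groups of spheres.
It has been calculated in finite ranges, by hand with the spectral sequence of May \cite{May64, Tangora} and later by machine.
At the prime $2$, the $E_2$ page of the May spectral sequence is the homology of a very explicit polynomial algebra, so here one can hope for statements that hold in every degree.
Lin \cite[Theorem 1.1]{Lin} found the following one.

\begin{theorem}\label{thm:main}
Let $n\ge 0$ and let $x$ be an element of the $E_2$ page of the May spectral sequence at the prime $2$ with $h_nx\neq 0$. Then $h_n^ix\neq 0$ for every $i\ge 0$.
\end{theorem}

Lin's argument compares two auxiliary spectral sequences and then deals with an extension problem.
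It passes through a general proposition on weighted complexes which does not hold as stated (see Remark \ref{rem:example}), and we know of no other proof.

Theorem \ref{thm:main} was proposed as a weak form of the conjecture that $E_2$ is nilpotent free.
Lin verified that conjecture in a large subalgebra by a machine computation of a Gr\"obner basis.
It turns out that the conjecture is better suited to induction than its weak form, and we prove it directly.

\begin{theorem}[Theorem \ref{thm:reduced}]
The $E_2$ page of the May spectral sequence at the prime $2$ has no nonzero nilpotent elements.
\end{theorem}

The idea is as follows.
May's complex is generated by the entries of a strictly upper triangular matrix $R$ with $dR=R^2$.
Once we set $h_a=R_{a,a+1}$ equal to zero, we can interchange the indices $a$ and $a+1$.
This symmetry shows that a smallest nonzero class of square zero would survive the inversion of some $h_a$.
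But inverting $h_a$ lets us eliminate two rows and two columns of $R$, and we can induct on the size of the matrix.
The complete proof is in Section \ref{sec:proof}.
Its only input is May's description of $E_2$, and it needs no auxiliary spectral sequence and no machine computation.

Section \ref{sec:gen} is a supplement which plays no part in the proof of Theorem \ref{thm:main}.
There we show that relations in $E_2$ can be tested on matrices of square zero (Theorem \ref{thm:detect}), and that the classes in May's conjecture \cite[Conjecture II.5.7]{May64} generate $E_2$ (Theorem \ref{thm:gen}).
We do not address whether the particular list of relations conjectured in \cite{Lin} is complete.

Several ingredients come from earlier work.
The matrix notation is Lin's, and Proposition \ref{prop:local} extends the computation of the localization at $h_0$ in \cite[\S 4.4]{Lin} to all $h_a$, by the usual Gaussian elimination for complexes.
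Lemma \ref{lem:swap} is a form of the standard constraint on the weight of a vector fixed by a root subgroup of $SL_2$ \cite[II.2]{Jantzen}.
The strategy of gaining an $SL_2$ symmetry one simple root at a time is familiar from Demazure's proof of Bott's theorem \cite{Demazure}.
Finally, the algebras $HX_N$ below are the cohomology rings of the first Frobenius kernels of the unitriangular groups, where the conjugation action and its weights are standard tools.
See Drupieski, Nakano and Ngo \cite{DNN} for large primes and Wright \cite{Wright} for the second cohomology at the prime $2$.

\section{Nilpotent Freeness of the \texorpdfstring{$E_2$}{E2} Page}\label{sec:proof}
In this section we recall May's complex, describe its symmetries and prove Theorem \ref{thm:main}.
All algebras are over $\bF_2$.

\subsection{May's complex and its gradings}
We use the indexing of \cite{Lin}.

\begin{theorem}[May \cite{May64}]
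The $E_2$ page is isomorphic as an algebra to the homology $HX$ of the differential algebra
$$X=\bF_2[R_{ij}: 0\le i<j],\qquad dR_{ij}=\sum_{i<k<j}R_{ik}R_{kj}.$$
The element $h_n$ is the class of $R_{n,n+1}$.
\end{theorem}

Let $X_N$ be the differential subalgebra generated by the $R_{ij}$ with $j\le N$, so that $X_{-1}=X_0=\bF_2$.
Its generators form a strictly upper triangular matrix $R$ with rows and columns indexed by $0,\dots,N$, and $dR=R^2$.
We are going to prove the following.

\begin{theorem}\label{thm:reduced}
The algebras $HX_N$ and $HX$ are nilpotent free.
\end{theorem}

\begin{definition}
Let $\epsilon_0,\dots,\epsilon_N$ be the standard basis of $\bZ^{N+1}$.
We give $R_{ij}$ the \emph{weight} $\epsilon_i-\epsilon_j$, the \emph{height} $j-i$ and the \emph{$u$-degree} $j-i-1$, and we extend these additively to monomials.
An element is \emph{homogeneous} if it is so for all three gradings.
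It is \emph{even} or \emph{odd} according to the parity of its $u$-degree.
An element of weight $\lambda$ has a \emph{descent at $a$} if $\lambda_a>\lambda_{a+1}$.
\end{definition}

The differential preserves weight and height and lowers the $u$-degree by one, so $HX_N$ inherits the gradings.
Its part of height zero is $\bF_2$.
Every nonzero homogeneous element of positive height has a descent.
Indeed, the smallest index $i$ that occurs in a nonconstant monomial has $\lambda_i>0$, and the largest index $j$ has $\lambda_j<0$.

\subsection{Conjugation}\label{sec:conj}
Fix $0\le a<N$ and write
$$b=a+1,\qquad h=R_{ab},\qquad \alpha=\epsilon_a-\epsilon_b,\qquad Y=X_N/(h).$$
The cycle $h$ has weight $\alpha$, height $1$ and $u$-degree $0$.
We have a long exact sequence
$$\cdots\longrightarrow HX_N\xrightarrow{\ h\ }HX_N\xrightarrow{\ \pi\ }HY\xrightarrow{\ \delta\ }HX_N\xrightarrow{\ h\ }HX_N\longrightarrow\cdots$$
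where $\delta[y]=[x]$ if $dy=hx$ in $X_N$.
The map $\delta$ lowers the weight by $\alpha$ and the $u$-degree by one.

Let $E$ be the matrix whose only nonzero entry is a $1$ in position $(a,b)$, and let $t$ be an indeterminate with $dt=0$.
The matrix
$$(1+tE)R(1+tE)^{-1}=R+t(ER+RE)$$
is strictly upper triangular, its $(a,b)$ entry is $h$, and its differential equals its square.
Hence sending $R$ to this matrix defines a map of differential algebras
$$\varphi_t=\sum_{k\ge 0}t^ke_k\colon X_N\longrightarrow X_N[t]$$
which fixes $h$.
Here $e_0$ is the identity, and $e_k$ lowers the weight by $k\alpha$ and lowers both the height and the $u$-degree by $k$.
Each $e_k$ is an $\bF_2[h]$-linear chain map, so it acts on $HX_N$ and $HY$ and commutes with $\pi$ and $\delta$.
We call a class \emph{$a$-invariant} if it is annihilated by $e_k$ for all $k>0$.

\begin{lemma}\label{lem:e}
We have $e_1=0$ on $HX_N$ and $e_1=\pi\delta$ on $HY$.
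A class annihilated by $e_1$ and by $e_k$ for all even $k>0$ is $a$-invariant.
\end{lemma}

\begin{proof}
Let $\partial=\partial/\partial h$.
The derivations $e_1$ and $d\partial+\partial d$ of $X_N$ both send $R$ to $ER+RE$, so they are equal.
Thus $e_1=0$ on $HX_N$.
If $dy=hx$, then $e_1y=d\partial y+x+h\partial x$, which gives $e_1=\pi\delta$ on $HY$.
Finally, the coefficient of $t^ks$ in $\varphi_{t+s}=\varphi_t\varphi_s$ shows that $e_{k+1}=e_ke_1$ when $k$ is even.
\end{proof}

\begin{lemma}\label{lem:swap}
If $z\in HY$ is homogeneous, $a$-invariant and has a descent at $a$, then $z=0$.
\end{lemma}

\begin{proof}
Over $Y$, the $2\times 2$ block of $R$ in rows and columns $a,b$ is zero.
Hence $GL_2(\bF_2)$, placed in this block, acts on the differential algebra $Y$ by conjugating $R$.
Consider the involution $\varphi=\sum_k e_k$ given by $1+E$, and the involution $\tau$ which interchanges the indices $a$ and $b$.
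They satisfy $\tau\varphi\tau=\varphi\tau\varphi$.
Since $\varphi z=z$, the class $w=\varphi\tau z$ satisfies $\tau w=w$.

The weight $\mu$ of $\tau z$ has $\mu_a<\mu_b$.
Subtracting $k\alpha$ with $k\ge 0$ preserves this inequality, so it holds for every weight occurring in $w$.
The opposite inequality then holds for every weight occurring in $\tau w$.
Therefore $w=0$, and so $z=0$.
\end{proof}

\subsection{Parity and torsion}
We apply Lemma \ref{lem:swap} twice.

\begin{proposition}\label{prop:even}
Every odd class in $HX_N$ is zero.
Consequently $\delta$ is injective on the odd part of $HY$.
\end{proposition}

\begin{proof}
Otherwise let $x$ be a nonzero homogeneous odd class of least height, and choose $a$ such that $x$ has a descent at $a$.
For even $k>0$ the class $e_kx$ is odd and of smaller height, so it is zero.
By Lemma \ref{lem:e}, $x$ is $a$-invariant, and by Lemma \ref{lem:swap}, $\pi x=0$.
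Hence $x=hx'$ with $x'$ odd and of smaller height, a contradiction.
The second statement follows by exactness.
\end{proof}

\begin{proposition}\label{prop:tower}
If $x\in HX_N$ is nonzero, homogeneous, $a$-invariant and has a descent at $a$, then $h^ix\neq 0$ for all $i$.
\end{proposition}

\begin{proof}
The class $hx$ is again homogeneous and $a$-invariant with a descent at $a$, so it is enough to show that $hx\neq 0$.
Suppose that $hx=0$, and write $x=\delta y$ with $y$ homogeneous.
Then $y$ has a descent at $a$, and $y$ is odd because $x$ is even.
For even $k>0$ the class $e_ky$ is odd and $\delta e_ky=e_kx=0$, so $e_ky=0$ by Proposition \ref{prop:even}.
Also $e_1y=\pi x$, which is zero by Lemma \ref{lem:swap}.
Thus $y$ is $a$-invariant.
Lemma \ref{lem:swap} now gives $y=0$, which contradicts $x\neq 0$.
\end{proof}

\subsection{Localization and the proof of the main theorem}

\begin{proposition}\label{prop:local}
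The algebra $h^{-1}HX_N$ is isomorphic to a polynomial algebra over $HX_{N-2}[h^{\pm 1}]$.
\end{proposition}

\begin{proof}
Let $M$ be obtained from $R$ by deleting the rows and columns $a,b$.
Let $c_a,c_b$ be the deleted columns and $r_a,r_b$ the deleted rows, each with its entries in positions $a,b$ removed.
Then $r_ac_b=0$ by triangularity, and $dR=R^2$ gives
$$dM=M^2+c_ar_a+c_br_b,\qquad dc_b=Mc_b+hc_a,\qquad dr_a=r_aM+hr_b.$$
Hence the strictly upper triangular matrix $M'=M+h^{-1}c_br_a$ satisfies
$$dM'=M^2+h^{-1}(Mc_br_a+c_br_aM)=(M')^2.$$
Let $z_1,\dots,z_{N-1}$ be the nonzero entries of $c_b$ and $r_a$.
The formulas above can be solved for $M$, $c_a$ and $r_b$.
So the entries of $M'$ above the diagonal, the $z_l$ and the $dz_l$ generate $h^{-1}X_N$ over $\bF_2[h^{\pm 1}]$.
They are as numerous as the original polynomial generators, so they are algebraically independent.
Therefore
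$$h^{-1}X_N\cong \bF_2[h^{\pm 1}]\otimes X_{N-2}\otimes\bigotimes_{l=1}^{N-1}\bF_2[z_l,dz_l]$$
as differential algebras.
Since $d(z^i(dz)^j)=iz^{i-1}(dz)^{j+1}$, the homology of $\bF_2[z,dz]$ is $\bF_2[z^2]$.
The result follows from the K\"unneth formula and the exactness of localization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduced}]
We use induction on $N$, starting from $HX_{-1}=HX_0=\bF_2$.
If $HX_N$ is not nilpotent free, it contains some $x\neq 0$ with $x^2=0$.
Squaring is additive and doubles the gradings, so we may take $x$ to be homogeneous, and of least height among such classes.
Its height is positive, so it has a descent at some $a$.
We have
$$0=\varphi_t(x^2)=\sum_k t^{2k}(e_kx)^2,$$
so every $e_kx$ has square zero.
By minimality $x$ is $a$-invariant.
By Proposition \ref{prop:tower}, $x$ is a nonzero nilpotent element of $h^{-1}HX_N$.
This contradicts Proposition \ref{prop:local}, because $HX_{N-2}$ is nilpotent free.

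Finally, $HX$ is the direct limit of the $HX_N$, so it is nilpotent free as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $h_n^ix=0$, then $(h_nx)^{i+1}=0$, and so $h_nx=0$ by Theorem \ref{thm:reduced}.
\end{proof}

\begin{remark}\label{rem:example}
The last proposition of \cite[\S 2.5]{Lin} concerns a complex $V$ with an integer weight and a differential $\delta_m+\delta_n$, where $\delta_k$ raises the weight by $k$ and $m<n$.
It asserts that all $h$-power torsion in the homology of $(V[h],\,\delta_m+h\delta_n)$ is annihilated by $h$.
Take $m=1$, $n=2$ and a basis $v_0,v_1,v_2,v_3$ with $v_i$ of weight $i$.
Put $\delta_1v_1=v_2$, $\delta_2v_0=v_2$ and $\delta_2v_1=v_3$, and let all other values be zero.
The differential of $V[h]$ is then
$$v_0\longmapsto hv_2,\qquad v_1\longmapsto v_2+hv_3,$$
and the homology is $\bF_2[h]/(h^2)$, generated by $v_3$.
So Theorem \ref{thm:main} is not a formal consequence of this shape of the differential.
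In our proof the additional input is the symmetry $\tau$.
\end{remark}

\section{Applications to Relations and Generators}\label{sec:gen}
In this section we draw two further conclusions from the results above.
Both are stated for $HX_N$ and pass to $HX$ in the limit.

\subsection{Detecting relations}

\begin{theorem}\label{thm:detect}
A cycle $x\in X_N$ is a boundary if and only if the polynomial $x$ vanishes at every strictly upper triangular matrix $\rho$ over $\overline{\bF}_2$ with $\rho^2=0$.
\end{theorem}

\begin{proof}
These matrices are the zeros of the ideal generated by the $dR_{ij}$, and this ideal contains all boundaries.
Conversely, if $x$ vanishes on them, the Nullstellensatz gives $x^r=\sum f_{ij}\,dR_{ij}$ for some $r\ge 1$ and $f_{ij}\in X_N$.
Then $x^{2r}=d\big(\sum f_{ij}^2R_{ij}\,dR_{ij}\big)$, and $[x]=0$ by Theorem \ref{thm:reduced}.
\end{proof}

For sets of indices $S,T$ of the same size, let $R_{S,T}$ be the minor of $R$ with rows $S$ and columns $T$.
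If $S$ and $T$ are disjoint and their union is an interval, then $R_{S,T}$ is a cycle (\cite[II.5]{May64}; see also \cite[\S 2.3]{Lin}).
We write $h_{S,T}$ for its class and call $S\cup T$ its \emph{support}.
The empty minor is $1$.
We also write $b_{ij}=[R_{ij}^2]$ and $b_{S,T}=[R_{S,T}^2]$, which is a polynomial in the $b_{ij}$.
The next lemma is a case of the relations of type (5) predicted in \cite[\S 2.4]{Lin}.

\begin{lemma}\label{lem:product}
Suppose that the supports $I\supset I''$ of $h_{S,T}$ and $h_{S'',T''}$ have the same largest element, and put $I'=I\setminus I''$.
Then
$$h_{S,T}\,h_{S'',T''}=\sum_{\substack{J\subset S\cap I'\\ 2|J|=|I'|}}h_{J,\,I'\setminus J}\;b_{S\setminus J,\,T''}.$$
\end{lemma}

\begin{proof}
We check the identity at a matrix $\rho$ as in Theorem \ref{thm:detect}.
Its $I\times I$ submatrix, which we also call $\rho$, is a differential on the vector space $W$ with basis $w_i$, $i\in I$.
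Put $|I|=2m$ and $w_J=\bigwedge_{j\in J}w_j$, and write $\omega_J$ for the coefficient of $w_J$ in $\omega\in\Lambda W$.
There is an element $\theta\in\Lambda^mW$ such that
$$(\Lambda\rho)(\omega)=(\theta\wedge\omega)_I\,\theta\qquad\text{for all }\omega\in\Lambda^mW.$$
Indeed, if $W$ is not acyclic, then $\rho$ has rank less than $m$ and we take $\theta=0$.
If $W$ is acyclic and $K=\ker\rho=\operatorname{im}\rho$, then $\Lambda^m\rho$ factors through the isomorphism of lines $\Lambda^m(W/K)\to\Lambda^mK$, and we take a suitably scaled generator of $\Lambda^mK$.
Setting $\omega=w_T$ gives $R_{S,T}(\rho)=\theta_S^2$.
This holds for every partition of $I$ into two sets of size $m$, so $\theta$ is unique.

The intervals $I'$ and $I''$ give a subcomplex $W'$ and the quotient $W''=W/W'$, with corresponding elements $\theta'$ and $\theta''$.
We claim that
\begin{equation}\label{eq:theta}
\theta''_{S''}\,\theta=\theta'\wedge(\Lambda\rho)(w_{T''})\qquad\text{in }\Lambda^mW.
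\end{equation}
If $W'$ is not acyclic, then $W$ and $W''$ are not both acyclic, and both sides vanish.
If $W'$ is acyclic, it is a free and hence injective module over $\overline{\bF}_2[\rho]/(\rho^2)$.
So the projection has a section $\sigma\colon W''\to W$ commuting with $\rho$, and $\theta=\theta'\wedge(\Lambda\sigma)\theta''$ by uniqueness.
Since $\theta'\wedge\rho(W')=0$, we may replace $w_{T''}$ by $(\Lambda\sigma)w_{T''}$ in \eqref{eq:theta}.
The claim then follows from the defining property of $\theta''$.

Taking the coefficient of $w_S$ in \eqref{eq:theta} and squaring gives the required identity.
\end{proof}

The reflection $R_{ij}\mapsto R_{N-j,N-i}$ is an automorphism of the differential algebra $X_N$.
It gives a corresponding formula for supports with the same smallest element.

\subsection{May's generators}

\begin{theorem}\label{thm:gen}
The classes $h_{S,T}$ and $b_{ij}$ generate the algebra $HX_N$.
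\end{theorem}

\begin{proof}
Let $A$ be the subalgebra they generate, and suppose that $x\notin A$ is homogeneous of least height.
Let $\lambda$ be its weight and choose $a$ with $m=\lambda_a-\lambda_{a+1}>0$.
We use the notation of Section \ref{sec:conj}.

Call a nonzero $h_{S,T}$ \emph{special} if its support ends at $a$ or begins at $b$.
These are exactly the nonzero generators whose weight $\mu$ has $\mu_a-\mu_b$ odd.
Let $A_0$ be the subalgebra generated by the other generators.
The involution $\tau$ permutes their nonzero images in $HY$, so $\tau\pi A_0=\pi A_0$.

The product of two special generators lies in $A_0$.
If both supports end at $a$, or both begin at $b$, this follows from Lemma \ref{lem:product} or its reflection.
Otherwise the product is a block triangular minor supported on the union of the two intervals.
Hence a homogeneous element of $A$ of weight $\mu$ lies in $A_0$ if $\mu_a-\mu_b$ is even, and is an $A_0$-linear combination of special generators if $\mu_a-\mu_b$ is odd.

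Next we check that $\delta\tau\pi g=g$ for every special $g=h_{S,T}$.
By reflection we may assume that the support ends at $a$, so that $a\in T$.
Then $\tau$ replaces column $a$ of the minor by column $b$, and $e_1$ changes it back.
By Lemma \ref{lem:e}, $\pi\delta\tau\pi g=\pi g$.
The classes $\delta\tau\pi g$ and $g$ have the same weight, and no monomial of this weight involves an index greater than $a$.
So $\pi$ is injective in this weight, and the two classes are equal.

Now consider $z=\tau\pi x$.
Its weight is $\lambda-m\alpha$, and its height and $u$-degree are those of $x$ lowered by $m$.
Recall that $x$ is even.
If $m$ is even, then $\delta z$ is odd and hence zero, so $z=\pi x'$ with $x'$ homogeneous.
By minimality $x'\in A$, and then $x'\in A_0$ by its weight.
If $m$ is odd, minimality and the weight give $\delta z=\sum f_lg_l$ with $f_l\in A_0$ and $g_l$ special.
Since $\delta$ is $HX_N$-linear and injective on the odd part of $HY$, it follows that $z=\sum\pi(f_l)\,\tau\pi(g_l)$.

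In both cases $\pi x=\tau z$ lies in $\pi A$.
Thus $x$ differs from an element of $A$ by $hx''$, where $x''$ is homogeneous of smaller height.
Both $h$ and $x''$ lie in $A$, so $x\in A$, a contradiction.
\end{proof}

\end{document}
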